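\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tM}{\tilde M}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\numberwithin{equation}{section}

\begin{document}

\title[The Lorentzian Calder\'on problem with partial data]{Carleman Estimates on Null Hypersurfaces and the Lorentzian Calder\'on Problem with Partial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Green's function of a wave operator $\Box_g+q$ on one side of a pseudoconvex hypersurface determines the Lorentzian metric and the potential on the other side, locally and up to the natural gauge. We apply this to the Lorentzian Calder\'on problem with partial data. The Dirichlet-to-Neumann map on an open piece of the boundary determines $g$ and $q$ near every strictly null-convex point of that piece, and in every region swept out from it by pseudoconvex hypersurfaces. The coefficients are arbitrary smooth functions of time and space, and convexity is assumed for only one of the two metrics.
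\end{abstract}

\maketitle

\section{Introduction}

In this article we prove uniqueness in the Calder\'on problem with partial data for wave operators with smooth time-dependent coefficients. The unknowns are a Lorentzian metric and a potential. Neither is assumed to be analytic in time, close to a model, or subject to a curvature bound. Our starting point is the work of Chung and Tzou \cite{CT} on the Schr\"odinger equation, where a Green's function, a Carleman estimate and a partial data theorem are obtained together. The same three objects appear here in Lorentzian signature.

By a \emph{spacetime} we mean a connected smooth Lorentzian manifold $(M,g)$ of dimension $d\geq3$ and signature $(-,+,\dots,+)$, with timelike boundary, together with a smooth proper function $t:M\to\R$ such that $dt$ is timelike. The future is the direction of increasing $t$. Given a real potential $q\in C^\infty(M)$, put
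\[
P=\Box_g+q,\qquad \Box_g=\operatorname{div}_g\nabla .
\]
The Green's functions $G^+$ and $G^-$ send $F$ to the solutions of $Pu=F$, $u|_{\partial M}=0$, which vanish for $t\ll0$ and for $t\gg0$ respectively.

Let $(M_j,g_j)$, $j=1,2$, be spacetimes with potentials $q_j$. An \emph{equivalence} on an open set $W\subset M_1$ is a pair $(\Phi,m)$, where $\Phi:W\to M_2$ is a local diffeomorphism preserving time orientation, $m>0$ is smooth, and
\begin{equation}\label{gauge}
\Phi^*g_2=m^{\frac4{d-2}}g_1,\qquad q_2\circ\Phi=m^{-\frac{d+2}{d-2}}P_1m .
\end{equation}
This is the natural gauge, because \eqref{gauge} is the same as
\begin{equation}\label{intertwine}
P_1(m\,v\circ\Phi)=m^{\frac{d+2}{d-2}}\,(P_2v)\circ\Phi\quad\text{for all }v.
\end{equation}
We call a real function $\rho$ \emph{pseudoconvex} at a point if, at that point,
\[
g(\nabla\rho,\nabla\rho)>0,\qquad \nabla^2\rho(X,X)>0\quad\text{for all null }X\neq0\text{ with }X\rho=0 .
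\]
Thus the level set is timelike, and light rays tangent to it bend towards larger values of $\rho$. Our central result says that the Green's function determines the operator across such a level set.

\begin{theorem}\label{green}
Suppose the interiors of $M_1$ and $M_2$ have an open set $V$ in common. Let $\rho\in C^\infty(V)$ be pseudoconvex for $g_1$ at $p\in V$, and let $U=\{\rho>\rho(p)\}$. Suppose the metrics, potentials and time orientations agree on $U$, and that
\[
(G_1^+F)|_U=(G_2^+F)|_U\quad\text{for all }F\in C_0^\infty(U).
\]
Then there is an equivalence $(\Phi,m)$ on a neighbourhood $W$ of $p$ with $\Phi=\id$ and $m=1$ on $W\cap U$.
\end{theorem}

We apply this to boundary measurements. For an open set $\Gamma\subset\partial M$ and $f\in C_0^\infty(\Gamma)$, let $u$ solve $Pu=0$, $u|_{\partial M}=f$, with $u=0$ for $t\ll0$. The partial Dirichlet-to-Neumann map is
\[
\Lambda^\Gamma f=\partial_\nu u|_\Gamma ,
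\]
where $\nu$ is the outward unit normal. When we compare two spacetimes, $\Gamma$ is an open subset of both boundaries. We fix the direction of time by requiring that at each point of $\Gamma$ some vector tangent to $\Gamma$ is future timelike for both metrics.

\begin{theorem}\label{main}
Suppose $\Lambda_1^\Gamma=\Lambda_2^\Gamma$. Let $\rho\in C^\infty(M_1)$ be such that
\begin{enumerate}
\item[(i)] $D=\{\rho\geq0\}$ is compact and $D\cap\partial M_1\subset\Gamma$;
\item[(ii)] $\rho$ is pseudoconvex for $g_1$ at each point of $D$;
\item[(iii)] at no point of $D\cap\partial M_1$ is $\nabla\rho$ an inward normal vector.
\end{enumerate}
Then there is an equivalence $(\Phi,m)$ on $\{\rho>0\}$ such that $\Phi$ is an embedding, and
\begin{equation}\label{normalization}
\Phi=\id,\quad m=1,\quad dm=0\quad\text{on }\{\rho>0\}\cap\partial M_1 .
\end{equation}
If $q_1=q_2=0$, then $m=1$ and $\Phi$ is an isometry. If $(M_1,g_1)=(M_2,g_2)$, then $q_1=q_2$ on $\{\rho>0\}$.
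\end{theorem}

Nothing is assumed about the geometry or the interior topology of the second spacetime. We single out a local and a global consequence. The boundary is \emph{strictly null-convex} at $p$ if $-r$ is pseudoconvex at $p$, where $r$ is a boundary defining function which is positive in the interior.

\begin{cor}\label{local}
If $\Lambda_1^\Gamma=\Lambda_2^\Gamma$ and $\partial M_1$ is strictly null-convex at $p\in\Gamma$, then the conclusions of Theorem \ref{main} hold in a neighbourhood of $p$.
\end{cor}

\begin{cor}\label{global}
Let $(M_0,g_0)$ be a compact connected Riemannian manifold of dimension at least two, with strictly convex boundary, which carries a function with positive definite Hessian. There is $\eps_0>0$ with the following property. Let $g_1$ be a smooth metric on $M_1=\R\times M_0$ within $\eps_0$ of $-dt^2+g_0$ in the uniform $C^1$ norm. Let $(M_2,g_2)$ be any spacetime with the same boundary $\Gamma=\R\times\partial M_0$, and let $q_1,q_2$ be any potentials. If $\Lambda_1^\Gamma=\Lambda_2^\Gamma$, there is an equivalence $(\Phi,m)$ in which $\Phi:M_1\to M_2$ is a diffeomorphism fixing the boundary. It is an isometry if $q_1=q_2=0$.
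\end{cor}

\begin{remark}
The convex function exists if $g_0$ has nonnegative curvature, or if $M_0$ is simply connected without focal points \cite{PSUZ}. Conjugate points are therefore allowed. For another example, the area radius of the Schwarzschild metric is pseudoconvex outside the photon sphere. By Theorem \ref{main}, measurements on a large cylinder determine the whole region between that cylinder and the photon sphere.
\end{remark}

Pseudoconvexity is H\"ormander's condition for unique continuation with smooth coefficients, and unique continuation can fail without it \cite{AB}. We do not know whether it can be removed from Theorem \ref{main}. We also make no claim about rough coefficients.

Let us place these results among earlier ones. For the Schr\"odinger equation, uniqueness from full data is due to Sylvester--Uhlmann \cite{SU}. Bukhgeim--Uhlmann \cite{BU} and Kenig--Sj\"ostrand--Uhlmann \cite{KSU} used Carleman estimates to reduce the data to two overlapping parts of the boundary, and Chung--Tzou \cite{CT} reached potentials in $L^{n/2}$. The overlap cannot be replaced by a gap, even on the ball; we give a short counterexample in Proposition \ref{gap}. For smooth Riemannian metrics and conductivities, a recent preprint \cite{OAI} proves uniqueness from any single boundary patch. The Lorentzian case is a principal remaining form of the problem.

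For time-independent coefficients the hyperbolic problem is solved by the boundary control method of Belishev and Belishev--Kurylev \cite{BeKu}. That method rests on Tataru's unique continuation theorem \cite{Tat}, and Eskin \cite{Esk} extended it to coefficients analytic in time. Smooth time-dependent potentials on a known background have been recovered in flat space \cite{St89}, including from partial data \cite{Kia}. They have also been recovered in some stationary and analytic geometries where the light ray transform is injective \cite{FIO,St17}. Alexakis--Feizmohammadi--Oksanen \cite{AFO1,AFO2} recover the potential on a known background satisfying curvature bounds, which covers perturbations of Minkowski space.

Much less is known when the metric is unknown. Stefanov--Yang \cite{SY} determine its boundary jet and its lens relation. Kurylev--Lassas--Uhlmann \cite{KLU} determine the conformal class when the equation is nonlinear, by a method that needs the nonlinearity. For the linear equation, Oksanen--Rakesh--Salo \cite{ORS} proved that the Minkowski metric is determined among its compactly supported globally hyperbolic perturbations. The introduction of \cite{Lin} cites further work of these authors related to the Minkowski metric, which we have not been able to consult. We therefore claim no novelty for the case of Corollary \ref{global} in which $g_0$ is Euclidean. We know of no earlier interior uniqueness theorem for a general smooth time-dependent metric, even near a boundary point.

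The idea of the proof is as follows. Take a null hypersurface whose generators near $p$ are almost tangent to $\partial U$. They then enter $U$ in both time directions. We can therefore launch a retarded and an advanced wave along this hypersurface from sources in $U$. For the first operator the two waves add up to a $C^2$ solution vanishing on the hypersurface. For the second operator, causality forces the same sources to produce a solution vanishing on a null hypersurface of $g_2$. A Carleman estimate now bounds a null component of the metric difference, on this hypersurface, by the metric difference in the bulk. Only a short interval of parallel hypersurfaces is needed to cover a small ball, and the length of that interval is the small factor which closes the estimate.

Several ingredients have precedents. Absorbing an unknown coefficient in a Carleman estimate is the Bukhgeim--Klibanov method \cite{BKl}. Pairing two waves with a common front is due to Rakesh--Salo \cite{RS}. Krishnan--Rakesh--Senapati \cite{KRS} integrate over translated fronts to treat time-dependent lower order terms in flat space, and distorted plane waves are the main tool of \cite{ORS}. Working with almost tangent rays and then stripping layers follows Uhlmann--Vasy \cite{UV} and Stefanov--Uhlmann--Vasy \cite{SUV}. Using source-generated solutions as coordinates and to separate points follows \cite{LLS,OAI}, and the exterior cap is used as in \cite{OAI}. Our contribution is the localization along almost tangent null hypersurfaces, together with an estimate for two general metrics that loses no derivatives.

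Section \ref{prelim} collects standard facts. Section \ref{waves} constructs progressing waves, and Section \ref{carleman} proves the Carleman estimate on null hypersurfaces. Theorem \ref{green} is proved in Section \ref{localsec}. Section \ref{foliation} continues the equivalence along a foliation, and Section \ref{inverse} deduces Theorem \ref{main} and its corollaries. The Appendix contains the boundary determination and the elliptic counterexample.

\section{Elementary Lorentzian Theory}\label{prelim}

\subsection{Green's Functions}
We use the following well-posedness result \cite[Theorem 24.1.1]{Hor}. If $k\geq0$, and $F\in H^k_{loc}(M)$ and $f\in H^{k+1}_{loc}(\partial M)$ vanish for $t<a$, then there is a unique $u\in H^{k+1}_{loc}(M)$ with $Pu=F$, $u|_{\partial M}=f$, and $u=0$ for $t<a$. It depends continuously on the data. In particular $G^\pm:H^k_{comp}\to H^{k+1}_{loc}$. Also $G^\pm Pu=u$ if $u\in H^1$ has compact support in the interior and $Pu\in L^2$. Green's formula gives
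\begin{equation}\label{dual}
\int (G^+F_1)F_2\,dV_g=\int F_1\,(G^-F_2)\,dV_g .
\end{equation}

Let $V_1$ be a neighbourhood of an interior point $p$. Near $p$, the coordinate length of a causal curve is at most a constant times the increment of $t$ along it. Finite speed of propagation therefore gives a neighbourhood $V_2\Subset V_1$ of $p$ with the following property, and with its time reverse.
\begin{enumerate}
\item[(FS)] Suppose $\supp F\subset V_2$ and $z\in\supp G^+F$. If $z\in V_2$ or $t(z)\leq t(p)$, then $z$ is reached from $\supp F$ by a future causal curve in $V_1$.
\end{enumerate}
Call a function $\psi$ on $V_1$ \emph{causal} if it is nondecreasing along future causal curves. For such $\psi$, (FS) gives
\begin{equation}\label{support}
\supp F\subset V_2\cap\{\pm(\psi-s)\geq0\}\ \Longrightarrow\ V_2\cap\supp G^\pm F\subset\{\pm(\psi-s)\geq0\}.
\end{equation}

\subsection{Equivalences}
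If $g'=m^{4/(d-2)}g$, then
\begin{equation}\label{conformal}
\Box_{g'}v=m^{-\frac{d+2}{d-2}}\big(\Box_g(mv)-v\,\Box_gm\big).
\end{equation}
This shows that \eqref{gauge} and \eqref{intertwine} are the same condition. It follows that equivalences can be composed and locally inverted.

Given $m>0$ on $M$, formula \eqref{gauge} with $\Phi=\id$ defines a new metric and potential, which we call a \emph{gauge transform}. It has the same causal curves and the same pseudoconvex functions, and its Green's functions are read off from \eqref{intertwine}. If $m=1$ and $dm=0$ on $\Gamma$, it has the same map $\Lambda^\Gamma$.

\begin{lemma}\label{rigid}
A conformal local diffeomorphism $\Phi$, defined on a connected open set and satisfying $\Phi^*g_2=e^{2f}g_1$, is determined by the values of $\Phi$, $d\Phi$ and $df$ at one point. This point may lie on the boundary.
\end{lemma}

\begin{proof}
The transformation law for the Levi-Civita connection expresses $\nabla d\Phi$ in terms of $d\Phi$ and $df$. Since $d\geq3$, the law for the Schouten tensors $S_j$ gives
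\[
\nabla^2f=S_1-\Phi^*S_2+df\otimes df-\tfrac12g_1(\nabla f,\nabla f)\,g_1 .
\]
Hence $(\Phi,d\Phi,df)$ solves an ordinary differential equation along every curve.
\end{proof}

\subsection{Pseudoconvexity}
Let $Q$ be a second order operator with smooth real coefficients near $0\in\R^d$. Suppose its principal symbol is dual to a Lorentzian metric for which $\rho$ is pseudoconvex at $0$, and that $\rho(0)=0$. Since $\{\rho=0\}$ is noncharacteristic, it is strongly pseudoconvex in H\"ormander's sense. We quote the following from \cite[Theorem 28.2.3, Proposition 28.3.3, Theorem 28.3.4]{Hor}. The weight is $\phi=\exp(\lambda(\rho-\beta|x|^2))-1$, with $\beta>0$ small and $\lambda$ large.

\begin{prop}\label{hormander}
There are a neighbourhood $V_0$ of $0$, a constant $c_0>0$ and a smooth function $\phi$ such that
\begin{equation}\label{weight}
\phi(0)=0,\qquad \phi\leq-c_0|x|^2\ \text{ on }V_0\cap\{\rho\leq0\},
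\end{equation}
and such that for $v\in C_0^\infty(V_0)$ and all large $\tau$,
\begin{equation}\label{bulk}
\int e^{2\tau\phi}\big(\tau|dv|^2+\tau^3|v|^2\big)\,dx\leq C\int e^{2\tau\phi}|Qv|^2\,dx .
\end{equation}
A smooth solution of $Qu=0$ which vanishes on $\{\rho>0\}$ near $0$ vanishes near $0$.
\end{prop}

\section{Progressing Waves}\label{waves}

Take coordinates centred at an interior point $p$ such that $x^0$ is causal and $dx^0$ is timelike. An \emph{optical function} is a smooth causal function $\theta$ with $d\theta$ null and nonzero. The integral curves of $\nabla\theta$ are its \emph{generators}. They are null geodesics along which $\theta$ is constant, and we parametrize them by $x^0$.

By Hamilton--Jacobi theory, data with nonzero differential on a slice $\{x^0=\text{const}\}$ extend locally to a unique optical function, which depends smoothly on the data and the slice. For a null covector $\xi$ at $p$ which is positive on future timelike vectors, let $\theta^\xi$ be the optical function equal to $\xi\cdot x$ on $\{x^0=0\}$. Then $\theta^\xi(p)=0$ and $d\theta^\xi(p)=\xi$.

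In the next lemma $V_2\Subset V_1$ are as in (FS), $N=d+3$, and $I$ is a bounded interval containing $\theta(V_2)$.

\begin{lemma}\label{progressing}
Let $\theta$ be an optical function on $V_1$ and $\gamma$ a generator with $\gamma([-3\eps,3\eps])\subset V_2$. Let $O^\pm\subset V_2$ be neighbourhoods of $\gamma(\pm\eps)$. There are smooth real functions $a_0,\dots,a_N$ on $V_2\cap\{|x^0|<3\eps\}$, with $a_0>0$ on $\gamma$, for which the following holds. Let $e_0,\dots,e_N\in H^1(I)$ satisfy $e_k'=e_{k-1}$, and put
\[
v=\sum_{k=0}^Na_k\,e_k(\theta).
\]
Then there are sources $F^\pm$, supported in $O^\mp\cap\supp v\cap\{|x^0|>\eps/2\}$ and smooth if $e_0$ is, such that
\[
G^\pm F^\pm=v+R^\pm\quad\text{on }V_2\cap\{-\eps/2<\pm x^0<2\eps\},
\]
\[
\|F^\pm\|_{L^2}\leq C\sum_k\|e_k\|_{H^1(I)},\qquad \|R^\pm\|_{C^2}\leq C\|e_N\|_{H^{N-1}(I)} .
\]
\end{lemma}

\begin{proof}
Put $T=2\nabla\theta+\Box_g\theta$, a first order operator along the generators. Since $d\theta$ is null,
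\[
P\big(a\,e(\theta)\big)=(Pa)\,e(\theta)+(Ta)\,e'(\theta).
\]
Solve $Ta_0=0$ and $Ta_{k+1}=-Pa_k$. On $\{x^0=0\}$ take $a_k=0$ for $k\geq1$, and take $a_0$ to be a cutoff function equal to one at $\gamma(0)$. All the $a_k$ are supported in a tube around $\gamma$, which we may make as thin as we like, and $Pv=(Pa_N)\,e_N(\theta)$.

Let $\zeta(x^0)$ rise from $0$ to $1$ in a short interval around $-\eps$. If this interval is short and the tube is thin, $F^+=[P,\zeta]v$ has the required support and bound. Let $\zeta_1(x^0)$ equal $1$ for $x^0\leq2\eps$ and $0$ for $x^0\geq5\eps/2$. Then $\zeta\zeta_1v$ has compact support in $V_2$, and
\[
P(\zeta\zeta_1v)=F^++\zeta\zeta_1Pv+[P,\zeta_1]v .
\]
Apply $G^+$. By \eqref{support} with $\psi=x^0$, the last term contributes nothing on $V_2\cap\{x^0<2\eps\}$. So we may take $R^+=-G^+(\zeta\zeta_1Pv)$, and its bound follows from $H^N\subset C^2$. The construction of $F^-$ is the time reverse, with the same $a_k$.
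\end{proof}

\begin{lemma}\label{jets}
Let $\gamma$ be a null geodesic with $\gamma(0)=p$, let $\eps>0$ be small, and let $O$ be a neighbourhood of $\gamma(\mp\eps)$. As $F$ ranges over the real functions in $C_0^\infty(O)$, the $1$-jets of $G^\pm F$ at $p$ take all values.
\end{lemma}

\begin{proof}
Otherwise there is $(b,Y)\in\R\times T_pM$, not zero, with $b\,u(p)+Yu(p)=0$ for all such $u=G^\pm F$. By linearity this also holds for complex $F$. For $\xi$ in an open subset of the null cone, the generator of $\theta^\xi$ through $p$ meets $\{x^0=\mp\eps\}$ inside $O$. Apply Lemma \ref{progressing} with $e_k(\sigma)=(i\lambda)^{-k}e^{i\lambda\sigma}$. This gives solutions with
\[
u(p)=a_0(p)+O(\lambda^{-1}),\qquad du(p)=i\lambda a_0(p)\,\xi+O(1).
\]
Letting $\lambda\to\infty$ shows $\xi(Y)=0$. These covectors span $T_p^*M$, so $Y=0$, and then $b=0$.
\end{proof}

\section{A Carleman Estimate on Null Hypersurfaces}\label{carleman}

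Let $Q$, $V_0$ and $\phi$ be as in Proposition \ref{hormander}, and let $\hat g$ be the metric of $Q$. Let $\theta$ be an optical function for $\hat g$ near $\overline{V_0}$. Write $\Sigma_s=\{\theta=s\}$, and let $d_\Sigma v$ be the differential of $v|_{\Sigma_s}$. Norms and measures are Euclidean.

\begin{prop}\label{trace}
Suppose $v\in H^1$ is real, has compact support in $V_0$, and satisfies $Qv\in L^2$. Then $v|_{\Sigma_s}\in H^1(\Sigma_s)$, and for all large $\tau$,
\begin{equation}\label{traceest}
\int_{\Sigma_s}e^{2\tau\phi}\big(|d_\Sigma v|^2+|v|^2\big)\,dS\leq C\int e^{2\tau\phi}|Qv|^2\,dx .
\end{equation}
The constant is independent of $s$, $\tau$ and $v$.
\end{prop}

\begin{proof}
First let $v$ be smooth. Fix a timelike vector field $Y$, and put
\[
J=(Yv)\nabla v-\tfrac12\hat g(\nabla v,\nabla v)\,Y .
\]
Then $\operatorname{div}J=(Yv)\Box_{\hat g}v+O(|dv|^2)$. The flux $\hat g(J,\nabla\theta)$ has a fixed sign, and its modulus is comparable to $|d_\Sigma v|^2$. Indeed, write $Y$ as a combination of $\nabla\theta$ and a second null vector. The flux is then a definite combination of $\hat g(\nabla\theta,\nabla v)^2$ and the squares of the derivatives of $v$ orthogonal to both null vectors.

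Apply the divergence theorem on $\{\theta<s\}$ to $e^{2\tau\phi}J$ and to $e^{2\tau\phi}v^2Y$. This bounds the left side of \eqref{traceest} by
\[
C\int e^{2\tau\phi}\big(|Qv|^2+\tau|dv|^2+\tau|v|^2\big)\,dx ,
\]
and \eqref{bulk} gives the result.

For general $v$, the mollifications $v_k$ converge to $v$ in $H^1$, and $Qv_k\to Qv$ in $L^2$ by Friedrichs' lemma. Their traces converge in $L^2(\Sigma_s)$, and by \eqref{traceest} they are Cauchy in $H^1(\Sigma_s)$.
\end{proof}

\section{Green's Functions Near a Pseudoconvex Point}\label{localsec}

Throughout this section we assume the hypotheses of Theorem \ref{green}, with $\rho(p)=0$. The metrics agree to infinite order at $p$, so the coordinates of Section \ref{waves} can be chosen to suit both. By \eqref{dual} and density,
\begin{equation}\label{equalgreen}
G_1^\pm F=G_2^\pm F\ \text{ on }U\quad\text{for all }F\in L^2_{comp}(U).
\end{equation}
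Since $\{\rho=0\}$ is timelike and $d\geq3$, some null geodesic $\gamma_0$ of $g_1$ is tangent to it at $p$. Near $p$, pseudoconvexity gives $\gamma_0\setminus\{p\}\subset U$. Hence $\gamma_0$ is also a geodesic of $g_2$.

\subsection{Wave Coordinates}
By Lemma \ref{jets} there are real $F^0,\dots,F^d\in C_0^\infty(U)$ such that the functions $z_1^l=G_1^+F^l$ have independent $1$-jets at $p$, with $z_1^0(p)=1$. Put $z_2^l=G_2^+F^l$. Near $p$ we have $P_jz_j^l=0$. On $U$ we have $z_1^l=z_2^l$, so their jets at $p$ agree. Thus the maps
\[
Z_j=(z_j^1/z_j^0,\dots,z_j^d/z_j^0)
\]
are charts near $p$ which agree on $U$. Near $p$, define
\[
\Phi=Z_2^{-1}\circ Z_1,\qquad m=\frac{z_1^0}{z_2^0\circ\Phi}.
\]
Then $z_1^l=m\,z_2^l\circ\Phi$ for all $l$, and $(\Phi,m)=(\id,1)$ on $U$.

Choose the smooth function $\mu>0$ so that the tensor
\[
h=\mu\,(\Phi^*g_2)^{-1}-g_1^{-1}
\]
has zero trace with respect to $g_1$. Define an operator $Q$ by
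\begin{equation}\label{Q}
Q(m\,v\circ\Phi)=\mu\,m\,(P_2v)\circ\Phi .
\end{equation}
On $U$ we have $\mu=1$, $h=0$ and $Q=P_1$. In particular $\rho$ is pseudoconvex for $Q$ at $p$.

\begin{lemma}\label{difference}
Near $p$, $|(Q-P_1)u|\leq C|h|\,\big(|u|+|\partial u|+|\partial^2u|\big)$ pointwise.
\end{lemma}

\begin{proof}
Write $Q-P_1=h^{ik}\partial_i\partial_k+b^i\partial_i+b$. This operator annihilates $z_1^0,\dots,z_1^d$, whose $1$-jets are independent. Solving these $d+1$ linear equations for $b^i$ and $b$ bounds them by $C|h|$.
\end{proof}

\subsection{Solutions Vanishing on Null Hypersurfaces}

\begin{prop}\label{pairs}
There is a nonempty open subset $\Xi$ of the null cone in $T_p^*M_1$ with the following property. For each $\xi\in\Xi$ there are optical functions $\theta_j$ for $g_j$ with
\[
\theta_1(p)=\theta_2(p)=0,\qquad d\theta_1(p)=\xi,
\]
and real functions $u_{1,s},u_{2,s}$, $|s|\leq s_0$, on a fixed neighbourhood of $p$, such that, uniformly in $s$:
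\begin{enumerate}
\item[(a)] $P_ju_{j,s}=0$, and $u_{1,s}=u_{2,s}$ on $U$;
\item[(b)] $u_{1,s}$ is bounded in $C^2$ and $u_{2,s}$ is bounded in $H^1$;
\item[(c)] for a smooth function $a_0>0$ independent of $s$,
\[
u_{1,s}=a_0(\theta_1-s)+O(|\theta_1-s|^2),\qquad du_{1,s}=a_0\,d\theta_1+O(|\theta_1-s|);
\]
\item[(d)] $u_{2,s}$ has zero trace on $\{\theta_2=s\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The optical functions.} Choose $\xi_0$ so that $\gamma_0$ is a generator of the $g_1$-optical function $\theta^{\xi_0}$. For $\xi$ near $\xi_0$ put $\theta_1=\theta^\xi$, and let $\gamma_\xi$ be its generator through $p$. Let $\theta_2$ be the $g_2$-optical function which equals $\theta_1$ on $\{x^0=-\eps\}$. Both functions exist on a neighbourhood $V_1$ of $p$ that does not depend on $\xi$ or on the small number $\eps$.

Choose $V_2$ so that (FS) holds for both metrics. Then fix $\eps$ so small that $\gamma_0([-3\eps,3\eps])\subset V_2$, and so that $\rho$ is strictly convex in the affine parameter along this segment.

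Since $\gamma_0(-\eps)\in U$, this point has a neighbourhood $O^-\subset U\cap V_2$ on which
\begin{equation}\label{entry}
\theta_2=\theta_1
\end{equation}
for all $\xi$ near $\xi_0$. For $\xi=\xi_0$, the curve $\gamma_0$ is a generator of $\theta_2$. Hence $\gamma_0(\eps)$ has a neighbourhood $O^+\subset U\cap V_2\cap\{0<x^0<2\eps\}$ with the following property, for all $\xi$ near $\xi_0$. Each generator of $\theta_2$ through $O^+$ stays in $V_2$ for $|x^0|\leq3\eps$, and meets $\{x^0=-\eps\}$ inside $O^-$.

Let $\Xi$ consist of those $\xi$ which are close enough to $\xi_0$ and satisfy $(\rho\circ\gamma_\xi)'(0)<0$. It is open. It is nonempty because $\nabla\rho(p)$ is not parallel to $\dot\gamma_0(0)$. For $\xi\in\Xi$ we have $\gamma_\xi([-3\eps,3\eps])\subset V_2$ and $\gamma_\xi(\pm\eps)\in O^\pm$. By convexity $\gamma_\xi([-\eps,0))\subset U$. This segment is therefore a generator of $\theta_2$ as well, and so $\theta_2(p)=\theta_1(p)=0$.

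\emph{Comparison on the exit side.} We claim that
\begin{equation}\label{exit}
\theta_2\leq\theta_1\quad\text{on }O^+ .
\end{equation}
For $s\in\R$, put
\[
e_{k,s}^\pm(\sigma)=\frac{(\sigma-s)^{k+1}}{(k+1)!}\,\mathbf 1_{\{\pm(\sigma-s)>0\}} .
\]
Let $z\in O^+$ and $s=\theta_2(z)$. Apply Lemma \ref{progressing} to $P_2$, the generator of $\theta_2$ through $z$, and the profiles $e_{k,s}^+$. We obtain a source $F$ supported in $O^-\cap\{\theta_2\geq s\}$. By \eqref{support} the $C^2$ remainder $R^+$ vanishes on $\{\theta_2<s\}$. Hence near $z$,
\[
G_2^+F=a_0(\theta_2-s)_++O(|\theta_2-s|^2),\qquad a_0(z)>0,
\]
and so $z\in\supp G_2^+F$. By \eqref{equalgreen}, $z\in\supp G_1^+F$. By \eqref{entry}, $F$ is supported in $\{\theta_1\geq s\}$. Now \eqref{support} for $g_1$ gives $\theta_1(z)\geq s$, which proves \eqref{exit}.

\emph{The solutions.} Apply Lemma \ref{progressing} to $P_1$, $\theta_1$ and $\gamma_\xi$. Let $F_s^+$ be the retarded source for the profiles $e_{k,s}^+$, and let $F_s^-$ be the advanced source for the profiles $e_{k,s}^-$. Define
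\[
u_{j,s}=G_j^+F_s^++G_j^-F_s^- .
\]
The sources are bounded in $L^2$ and are supported in a fixed compact subset of $U$. This gives (a), and the bound for $u_{2,s}$ in (b). The two one-sided expansions have the same amplitudes, so near $p$
\[
u_{1,s}=\sum_{k=0}^Na_k\frac{(\theta_1-s)^{k+1}}{(k+1)!}+R_s^++R_s^- .
\]
The remainders are bounded in $C^2$, and by \eqref{support} each vanishes on one side of $\{\theta_1=s\}$. This gives (c) and the rest of (b).

Finally, \eqref{entry} and \eqref{exit} show that
\[
\supp F_s^+\subset O^-\cap\{\theta_1\geq s\}\subset\{\theta_2\geq s\},\qquad
\supp F_s^-\subset O^+\cap\{\theta_1\leq s\}\subset\{\theta_2\leq s\}.
\]
By \eqref{support} for $g_2$, each of the $H^1$ functions $G_2^\pm F_s^\pm$ vanishes on one side of $\{\theta_2=s\}$. This gives (d).
\end{proof}

\subsection{Proof of Theorem \ref{green}}
Since $d\geq3$, the null cone is an irreducible quadric. A quadratic form vanishing on $\Xi$ is therefore a multiple of $g_1^{-1}(p)$, and it is zero if it is also trace free. So we can choose finitely many covectors in $\Xi$ whose optical functions $\theta_1^{(l)}$ satisfy
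\begin{equation}\label{span}
|h|^2\leq C\sum_l\big|h(d\theta_1^{(l)},d\theta_1^{(l)})\big|^2\quad\text{near }p.
\end{equation}
Take $\phi$ and $V_0$ from Proposition \ref{hormander} for the operator $Q$ in \eqref{Q}. Shrink $V_0$ so that all the objects above are defined near its closure. Let $B_\delta$ be the coordinate ball of small radius $\delta$ about $p$. Constants written $C$ will not depend on $\delta$, $s$ or $\tau$.

Fix one of the chosen covectors and drop the index $l$. The function $\theta=\theta_2\circ\Phi$ is optical for $Q$, and $\theta(p)=0$. Its level set $\Sigma_s$ meets $B_\delta$ only if $|s|\leq C\delta$. For such $s$ put
\[
w_s=u_{1,s}-m\,u_{2,s}\circ\Phi .
\]
By Proposition \ref{pairs}, $w_s$ is bounded in $H^1$, vanishes on $U$, and equals $u_{1,s}$ on $\Sigma_s$. Also $Qw_s=(Q-P_1)u_{1,s}$, so Lemma \ref{difference} gives
\begin{equation}\label{source}
|Qw_s|\leq C|h| .
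\end{equation}

Next we show that the trace of $w_s$ controls a component of $h$. On $\Sigma_s\cap B_\delta$ we have $|\theta_1-s|\leq C\delta$. For small $\delta$, the first formula in (c) gives $|\theta_1-s|\leq C|w_s|$ there. The second formula then gives
\[
|d_\Sigma\theta_1|\leq C\big(|d_\Sigma w_s|+|w_s|\big).
\]
Write $d\theta_1=\lambda\,d\theta+\eta$, with $\lambda$ and $\eta$ bounded and $|\eta|\leq C|d_\Sigma\theta_1|$. The covector $d\theta_1$ is null for $g_1^{-1}$, and $d\theta$ is null for $g_1^{-1}+h$. Hence on $\Sigma_s\cap B_\delta$,
\begin{equation}\label{pointwise}
|h(d\theta_1,d\theta_1)|=\big|(g_1^{-1}+h)(d\theta_1,d\theta_1)\big|\leq C|\eta|\leq C\big(|d_\Sigma w_s|+|w_s|\big).
\end{equation}

Choose $\chi\in C_0^\infty(B_{2\delta})$ with $0\leq\chi\leq1$ and $\chi=1$ near $\overline{B_\delta}$. Apply Proposition \ref{trace} to $\chi w_s$, for which
\[
Q(\chi w_s)=\chi Qw_s+[Q,\chi]w_s .
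\]
Both $h$ and $w_s$ are supported in $\{\rho\leq0\}$. On the part of this set outside $B_\delta$ we have $\phi\leq-c_0\delta^2$, by \eqref{weight}. Using \eqref{source} and \eqref{pointwise}, we obtain
\[
\int_{\Sigma_s\cap B_\delta}e^{2\tau\phi}|h(d\theta_1,d\theta_1)|^2\,dS
\leq C\int_{B_\delta}e^{2\tau\phi}|h|^2\,dx+C_\delta\,e^{-2c_0\delta^2\tau}.
\]
Now integrate over $|s|\leq C\delta$, use the coarea formula, and sum over $l$. By \eqref{span},
\[
\int_{B_\delta}e^{2\tau\phi}|h|^2\,dx\leq C\delta\int_{B_\delta}e^{2\tau\phi}|h|^2\,dx+C_\delta\,e^{-2c_0\delta^2\tau}.
\]
Fix $\delta$ so that $C\delta\leq1/2$, absorb the first term on the right, and let $\tau\to\infty$. It follows that $h=0$ on $B_\delta\cap\{\phi>-c_0\delta^2\}$, which is a neighbourhood of $p$.

By Lemma \ref{difference}, $Q=P_1$ near $p$. In particular $\Phi^*g_2=\mu g_1$. Write $\mu=m_*^{4/(d-2)}$. Then \eqref{Q} and \eqref{conformal} show that, for some function $q_*$,
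\[
P_1u=\frac m{m_*}\,(\Box_{g_1}+q_*)\Big(\frac{m_*}m\,u\Big)\quad\text{for all }u.
\]
Comparing first order terms gives $d(m_*/m)=0$. Both functions equal one on $U$, so $m_*=m$ near $p$. The identity $Q=P_1$ is now exactly \eqref{intertwine}. \qed

\section{Continuation Along a Foliation}\label{foliation}

From now on we assume the hypotheses of Theorem \ref{main}.

\subsection{An Exterior Cap}
Fix an open set $\Gamma'\Subset\Gamma$ containing $D\cap\partial M_1$. The boundary is noncharacteristic, so Borel's lemma gives functions $m_j>0$ on $M_j$ such that $m_j=1$ and $dm_j=0$ on $\partial M_j$, and $P_jm_j$ vanishes to infinite order on $\Gamma'$. If $q_j=0$ we take $m_j=1$. The corresponding gauge transforms preserve the hypotheses of Theorem \ref{main} and the normalization \eqref{normalization}. We may thus assume that $q_1$ and $q_2$ vanish to infinite order on $\Gamma'$.

Use boundary normal coordinates for each metric, so that $g_j=dr^2+k_j(r,y)$ with $r\geq0$ and $y\in\Gamma'$. The following is proved in the Appendix.

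\begin{lemma}\label{boundary}
The tensor $k_1-k_2$ vanishes to infinite order at $r=0$.
\end{lemma}

Choose $b\in C_0^\infty(\Gamma')$ with $b\geq0$, and with $b>0$ on $D\cap\partial M_1$. Attach the cap
\[
E=\{-b(y)<r<0\}
\]
to both manifolds, and put $\tM_j=M_j\cup\overline E$. On $E$ use a smooth extension of $g_1$ and the potential zero. By Lemma \ref{boundary} this extends both operators smoothly. Extend the time functions $t_j$ and the function $\rho$ smoothly too. If $b$ is small in $C^1$, then $\tM_1$ and $\tM_2$ are spacetimes whose time orientations agree on $E$. The set $D$ lies in the interior of $\tM_1$. From now on $G_j^\pm$ denotes the Green's functions of $\tM_j$.

\begin{lemma}\label{cap}
For $F\in C_0^\infty(E)$ we have $G_1^\pm F=G_2^\pm F$ on $E$.
\end{lemma}

\begin{proof}
Let $u_1=G_1^+F$. Its trace $f$ on $\partial M_1$ is supported in $\supp b\subset\Gamma$. Let $u_2$ be the forward solution of $P_2u_2=0$ on $M_2$ with boundary value $f$. Since $\Lambda_1^\Gamma=\Lambda_2^\Gamma$, the two solutions have the same Cauchy data on $\Gamma$. The function equal to $u_2$ on $M_2$ and to $u_1$ on $\overline E$ is therefore locally $C^{1,1}$. It solves $P_2u=F$, and it vanishes on $\partial\tM_2$ and for $t_2\ll0$. So it is $G_2^+F$. The advanced case follows from \eqref{dual}.
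\end{proof}

\subsection{Matching the Green's Functions}
For $c\geq0$ define the open set
\[
U_c=E\cup\{x\in M_1\mid\rho(x)>c\}.
\]
Every component of $U_c$ meets $E$, since otherwise $\rho$ would have a critical point in $D$. A \emph{matching at level $c$} is an equivalence $(\Phi,m)$ from $U_c$ into the interior of $\tM_2$ such that $\Phi$ is injective and $(\Phi,m)=(\id,1)$ on $E$. By Lemma \ref{rigid} there is at most one.

\begin{lemma}\label{ucp}
If $u\in C^\infty(U_c)$ solves $P_1u=0$ and vanishes on $E$, then $u=0$.
\end{lemma}

\begin{proof}
Otherwise $\rho$ attains a maximum on $\supp u$ at some point of $D\cap U_c$, because $D$ is compact. This contradicts the last statement of Proposition \ref{hormander}.
\end{proof}

\begin{lemma}\label{matchgreen}
Let $(\Phi,m)$ be a matching at level $c$. For $F\in C_0^\infty(U_c)$, define $F'\in C_0^\infty(\Phi(U_c))$ by $F=m^{(d+2)/(d-2)}F'\circ\Phi$. Then
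\begin{equation}\label{greenid}
G_1^\pm F=m\,(G_2^\pm F')\circ\Phi\quad\text{on }U_c .
\end{equation}
\end{lemma}

\begin{proof}
Let $K^\pm F$ be the difference of the two sides. By \eqref{intertwine}, $P_1K^\pm F=0$ on $U_c$. Since $\Phi^*dV_{g_2}=m^{2d/(d-2)}dV_{g_1}$, the operators $K^\pm$ satisfy \eqref{dual}. If $F$ is supported in $E$, Lemmas \ref{cap} and \ref{ucp} give $K^\pm F=0$ on $U_c$. By \eqref{dual} it follows that $K^\pm F=0$ on $E$ for every $F\in C_0^\infty(U_c)$. Lemma \ref{ucp} applies again.
\end{proof}

\subsection{Crossing a Leaf}
Let $(\Phi,m)$ be a matching at a level $c>0$, and let $S=D\cap\{\rho=c\}$. Near each point of $S$, the set $\{\rho>c\}$ is contained in $U_c$.

\begin{lemma}\label{frontier}
Each $p\in S$ has a neighbourhood $V_p$ carrying an equivalence which agrees with $(\Phi,m)$ on $V_p\cap\{\rho>c\}$.
\end{lemma}

\begin{proof}
The level set through $p$ is timelike. We can therefore choose a short future null geodesic $\gamma_1$ which ends at $p$ and along which $\rho$ has negative derivative. Apart from its endpoint it lies in $U_c$. Its image $\gamma_2=\Phi\circ\gamma_1$ is a future null geodesic up to parametrization.

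\emph{The image converges.} Take a future timelike vector field $Y$ near $p$ with $Y\rho>0$. Its flow, for a short fixed time, joins all points of $\gamma_1$ near $p$ to a compact subset of $U_c$, by curves lying in $U_c$. Applying $\Phi$, we see that the increasing function $t_2\circ\gamma_2$ is bounded above. Since $t_2$ is proper, $\gamma_2$ stays in a compact set. It then has finite length in an auxiliary Riemannian metric, and so converges to a point $p_2\in\tM_2$. Extend $\tM_2$ slightly across its boundary and use a convex normal neighbourhood of $p_2$. This shows that $\gamma_2$ has finite affine length and is smooth up to $p_2$.

\emph{The conformal factor converges.} Put $y=m^{-2/(d-2)}$ along $\gamma_1$. Affine parameters $s_j$ on $\gamma_j$ can be chosen with $ds_2=y^{-2}ds_1$. Let $\kappa_j=\Ric_{g_j}(\dot\gamma_j,\dot\gamma_j)/(d-2)$. The transformation law for the Ricci tensor reads
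\[
\kappa_2=y^4\Big(\kappa_1+\frac1y\frac{d^2y}{ds_1^2}\Big).
\]
It follows that $\varphi\mapsto y\varphi$ maps the solutions of $d^2\varphi/ds_2^2+\kappa_2\varphi=0$ bijectively onto the solutions of $d^2\psi/ds_1^2+\kappa_1\psi=0$. Both equations are regular up to the endpoint. By avoiding two lines in the solution space, we can choose $\varphi$ so that neither $\varphi$ nor $y\varphi$ vanishes there. Hence $m$ has a finite positive limit along $\gamma_1$.

\emph{The map extends smoothly.} By Lemma \ref{jets} there is a real $F\in C_0^\infty(U_c)$ such that $u_1=G_1^+F$ is positive at $p$. Put $u_2=G_2^+F'$. Taking the limit of \eqref{greenid} along $\gamma_1$ gives $u_2(p_2)>0$. In particular $p_2$ is an interior point.

Where $u_j>0$, define $\bar g_j=u_j^{4/(d-2)}g_j$. By \eqref{greenid}, $\Phi$ is an isometry for these metrics on the part of $U_c$ near $p$. Take $x_0\in\gamma_1$ so close to $p$ that the final segments of $\gamma_1$ and $\gamma_2$ lie in convex normal neighbourhoods for $\bar g_1$ and $\bar g_2$. With the exponential maps of these metrics,
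\[
\tilde\Phi=\exp_{\Phi(x_0)}\circ\,d\Phi_{x_0}\circ\exp_{x_0}^{-1}
\]
is a diffeomorphism from a neighbourhood of $p$ to a neighbourhood of $p_2$. If $x$ is near $p$, then $\rho$ decreases along the geodesic from $x_0$ to $x$. If also $\rho(x)>c$, this geodesic lies in $U_c$, and so $\tilde\Phi(x)=\Phi(x)$. Likewise $\tilde m=u_1/(u_2\circ\tilde\Phi)$ is a smooth positive extension of $m$.

Now identify neighbourhoods of $p$ and $p_2$ by $\tilde\Phi$. Make a gauge transform on $\tM_2$ by a positive function equal to $1/\tilde m$ near $p_2$. The metrics and potentials then agree on $\{\rho>c\}$ near $p$, and by \eqref{greenid} so do the Green's functions. Theorem \ref{green} gives an equivalence near $p$. Composing it with $(\tilde\Phi,\tilde m)$ proves the lemma.
\end{proof}

\begin{prop}\label{step}
If there is a matching at a level $c>0$, there is one at some level $c'$ with $0<c'<c$.
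\end{prop}

\begin{proof}
\emph{Gluing.} By (iii) and a partition of unity, there is a vector field $Y$ near $S$ with $Y\rho=1$ which points strictly out of $M_1$ along $S\cap\partial M_1$. Shrink each $V_p$ of Lemma \ref{frontier} to a flow box of $Y$ over a small ball in $\{\rho=c\}$. If $p\notin\partial M_1$, take $V_p$ inside the interior of $M_1$. If $p\in\partial M_1$, arrange that $Yr<0$ on $V_p$ and that $V_p\cap E=V_p\cap\{r<0\}$.

In both cases the forward flow in $V_p$ preserves $U_c$ and enters $\{\rho>c\}$. Hence $V_p\cap U_c$ is connected. Also, each component of $V_p\cap V_{p'}$ is a flow box, and so meets $\{\rho>c\}$. By Lemma \ref{rigid} the local equivalences agree with one another and with $(\Phi,m)$. They define an equivalence, still written $(\Phi,m)$, on an open set $W\supset U_c\cup S$. Since $D$ is compact, $U_{c'}\subset W$ when $c'$ is close to $c$.

\emph{Injectivity.} Suppose $\Phi$ is not injective on any $U_{c'}$ with $c'<c$. Then there are $x_k\neq y_k$ in $U_{c-1/k}$ with $\Phi(x_k)=\Phi(y_k)$, and we may assume $x_k\notin U_c$. After passing to a subsequence, $x_k\to p\in S$ and $y_k\to z$. Here either $z\in D\cap\{\rho\geq c\}$, or all the $y_k$ lie in $E$. In both cases $m(y_k)$ has a positive limit, and \eqref{greenid} passes to the limit at $p$ and at $z$. So for some constant $\lambda>0$,
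\begin{equation}\label{proportional}
G_1^\pm F(z)=\lambda\,G_1^\pm F(p)\quad\text{for all }F\in C_0^\infty(U_c).
\end{equation}
We have $z\neq p$, because $\Phi$ is injective near $p$.

Suppose that $t_1(z)\leq t_1(p)$; the other case is the time reverse. Take a null geodesic which arrives at $p$ from $\{\rho>c\}$. By Lemma \ref{jets} there are sources $F\in C_0^\infty(U_c)$, supported arbitrarily close to $p$, with $G_1^+F(p)\neq0$. By (FS), with $z\notin V_1$, such a source has $G_1^+F(z)=0$. This contradicts \eqref{proportional}.
\end{proof}

\section{The Inverse Problem}\label{inverse}

\subsection{Recovering the Coefficients}

\begin{proof}[Proof of Theorem \ref{main}]
For large $c$ we have $U_c=E$, and the identity is a matching. Let $c_*\geq0$ be the infimum of the levels at which a matching exists. Matchings are unique, so their union is a matching at level $c_*$. By Proposition \ref{step}, $c_*=0$.

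The resulting map $\Phi$ is open, injective, and equal to the identity on $E$. Hence it embeds $\{\rho>0\}\subset M_1$ into $M_2$, and it sends interior points to interior points. The normalization \eqref{normalization} follows by continuity from $E$. Undoing the initial gauge transforms gives the first assertion.

If $q_1=q_2=0$, no gauge transform was made, and \eqref{gauge} gives $\Box_{g_1}(m-1)=0$ on $U_0$. Lemma \ref{ucp} shows that $m=1$.

Finally, suppose that $(M_1,g_1)=(M_2,g_2)$. Each component of $\{\rho>0\}$ contains a boundary point. There \eqref{normalization} determines $d\Phi$, since $d\Phi$ fixes the tangent space of the boundary and preserves the inward unit normal. Lemma \ref{rigid} gives $\Phi=\id$. Then \eqref{gauge} gives $m=1$ and $q_1=q_2$.
\end{proof}

\subsection{Local and Global Consequences}

\begin{proof}[Proof of Corollary \ref{local}]
In coordinates centred at $p$, take $\rho=\delta-r-\beta|x|^2$. Choose first $\beta>0$ and then $\delta>0$ small, and extend $\rho$ to be negative away from $p$. Conditions (i)--(iii) hold, and $\rho(p)>0$.
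\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
Let $\kappa$ be the convex function on $M_0$. Any two points of $M_0$ are joined by a geodesic, because the boundary is strictly convex. So a point at which $\nabla\kappa$ vanishes, or is an inward normal, must be the unique minimum point of $\kappa$. Since $\dim M_0\geq2$, a small perturbation gives a second strictly convex function $\kappa'$ with a different minimum point. Surround the two minimum points by disjoint closed coordinate balls or half balls $K$ and $K'$. We take these so small that $M_0\setminus(K\cup K')$ is connected and meets the boundary.

Choose $c>\min\kappa$ with $\{\kappa\leq c\}\subset K$, and put
\[
\rho_\beta=\kappa(x)-c-\beta t^2 .
\]
The set $\{\rho_\beta\geq0\}$ is compact, and on it $\beta|t|\leq C\sqrt\beta$. Hence on this set
\[
d\rho_\beta=d\kappa+O(\sqrt\beta),\qquad \nabla^2_{g_1}\rho_\beta=\nabla^2_{g_0}\kappa+O(\eps_0+\sqrt\beta).
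\]
The spatial part of a null vector is comparable in length to the whole vector. So $\rho_\beta$ satisfies (i)--(iii) if $\eps_0$ and $\beta$ are small, depending only on $(M_0,g_0)$ and our choices.

Apply Theorem \ref{main} and let $\beta\to0$. The equivalences are compatible by Lemma \ref{rigid} and \eqref{normalization}, so we obtain an equivalence on $\R\times(M_0\setminus K)$. The function $\kappa'$ gives another on $\R\times(M_0\setminus K')$. These agree on their connected overlap, for the same reason. We now have an equivalence on all of $M_1$, with $m=1$ if $q_1=q_2=0$. The map $\Phi$ fixes the boundary and preserves the interior.

It remains to show that $\Phi$ is bijective. There is $T>0$ such that every point $(t,x)\in M_1$ lies on a future causal curve from a boundary point at time $t-T$ to a boundary point at time $t+T$. On the boundary, $t_2$ is proper and increases along $\partial_t$. Hence $t_2\circ\Phi\to\pm\infty$ uniformly as $t\to\pm\infty$. So $\Phi$ is a proper local diffeomorphism, and therefore a covering of $M_2$. A boundary point has exactly one preimage, so $\Phi$ is a diffeomorphism.
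\end{proof}

\section{Appendix}

\subsection{Boundary Determination}
Results of this kind are due to Lee--Uhlmann \cite{LU} and, in Lorentzian signature, to Stefanov--Yang \cite{SY}. We give a proof in our gauge, using evanescent solutions.

\begin{proof}[Proof of Lemma \ref{boundary}]
Fix a point of $\Gamma'$ and a vector tangent to $\Gamma'$ there which is timelike for both metrics. The nonzero covectors annihilating it are spacelike for both $k_1$ and $k_2$. So there is an open set of covectors $\eta$ which are spacelike for both near this point. Fix such an $\eta$, and put $\omega_j=k_j^{-1}(\eta,\eta)^{1/2}|_{r=0}$. We have
\[
P_j=\partial_r^2+\tfrac12\tr(k_j^{-1}\partial_rk_j)\,\partial_r+\Box_{k_j}+q_j .
\]
Substitute $\sigma=\lambda r$ and expand the coefficients in Taylor series at $r=0$. This gives
\[
\lambda^{-2}e^{-i\lambda y\cdot\eta}P_je^{i\lambda y\cdot\eta}\sim\sum_{l\geq0}\lambda^{-l}P_j^{(l)},\qquad P_j^{(0)}=\partial_\sigma^2-\omega_j^2,
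\]
where the coefficients of $P_j^{(l)}$ are polynomials in $\sigma$.

Let $\chi(y)$ be a cutoff near the chosen point. There is a unique formal solution
\[
e^{i\lambda y\cdot\eta}\sum_{l\geq0}\lambda^{-l}v_{j,l}(y,\sigma)
\]
with boundary value $\chi e^{i\lambda y\cdot\eta}$ in which each $v_{j,l}$ is a polynomial in $\sigma$ times $e^{-\omega_j\sigma}$. Its first term is $v_{j,0}=\chi e^{-\omega_j\sigma}$, and all its terms are supported over $\supp\chi$. Truncate the series and cut it off in $r$. By well-posedness, the result differs from the true forward solution, in $C^1$ on compact sets, by an arbitrarily high power of $\lambda^{-1}$. Thus $\Lambda_1^\Gamma=\Lambda_2^\Gamma$ implies
\[
\partial_\sigma v_{1,l}=\partial_\sigma v_{2,l}\quad\text{at }\sigma=0,\text{ for all }l.
\]
The case $l=0$ gives $\omega_1=\omega_2=:\omega$ for an open set of $\eta$. Hence $k_1=k_2=:k$ at $r=0$.

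Suppose inductively that $k_1-k_2=r^lA/l!+O(r^{l+1})$ with $l\geq1$. The potentials vanish to infinite order, so the operators $P_j^{(i)}$ and the amplitudes $v_{j,i}$ agree for $i<l$. With indices raised by $k$, the difference $z=v_{1,l}-v_{2,l}$ satisfies
\[
(\partial_\sigma^2-\omega^2)z=-\Big(\frac{\sigma^l}{l!}A(\eta,\eta)-\frac{\omega\,\sigma^{l-1}}{2(l-1)!}\tr A\Big)\chi e^{-\omega\sigma},\qquad z=\partial_\sigma z=0\text{ at }\sigma=0 .
\]
Multiply by $e^{-\omega\sigma}$ and integrate over $\sigma>0$. The left side gives zero, and we obtain $A(\eta,\eta)=\omega^2\tr A$. This holds for an open set of $\eta$, so $A=(\tr A)k$. Taking the trace gives $(d-2)\tr A=0$, and therefore $A=0$.
\end{proof}

\subsection{Disjoint Sets in the Elliptic Problem}
On the ball, the theorem of \cite{CT} uses neighbourhoods of two opposite closed hemispheres. We show that these cannot be replaced by any smaller pair of opposite caps. The example is in the spirit of those of Daud\'e--Kamran--Nicoleau \cite{DKN} on cylinders with disconnected boundary. It is not used elsewhere in the paper.

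\begin{prop}\label{gap}
Let $\Omega$ be the unit ball in $\R^n$, $n\geq3$, let $\omega$ be a unit vector, and let $0<\eps<1$. Put ${\bf F}=\{x\in\partial\Omega\mid x\cdot\omega>\eps\}$ and ${\bf B}=-{\bf F}$. There are distinct nonnegative $q_1,q_2\in C^\infty(\overline\Omega)$ such that the Dirichlet-to-Neumann maps of $-\Delta+q_j$ satisfy $\Lambda_{q_1}f=\Lambda_{q_2}f$ on ${\bf F}$ for all $f\in C_0^\infty({\bf B})$.
\end{prop}

\begin{proof}
Map $\Omega$ onto a half space by a M\"obius transformation which sends $-\omega$ to $0$, $\omega$ to $\infty$, and the equatorial disc to the unit hemisphere. In polar coordinates $(e^s,\vartheta)$ this identifies $\Omega$ with $\R\times S_+^{n-1}$. We have $ds^2+d\vartheta^2=\lambda^2dx^2$ for a function $\lambda>0$, and $x\cdot\omega=\tanh s$ on $\partial\Omega$.

Fix $a>0$ with $\tanh a<\eps$. Let $V_1\geq0$ be a nonzero smooth function and $V_2$ a nontrivial translate of it, both supported in $(-a,a)$. Put $q_j=\lambda^2V_j(s)$. By conformal covariance, the Dirichlet problem for $-\Delta+q_j$ corresponds to that for
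\[
-\partial_s^2-\Delta_\vartheta+\tfrac14(n-2)^2+V_j(s).
\]
Expanding in Dirichlet eigenfunctions of the hemisphere reduces this to operators $-\partial_s^2+\mu^2+V_j$ on $\R$, with $\mu>0$.

Let $\varphi_\pm$ be the solutions of the homogeneous equation which equal $e^{\mp\mu s}$ for $\pm s\geq a$. For $s'<-a$ and $s>a$, the Green's function on $\R$ is $e^{-\mu(s-s')}$ divided by their Wronskian. Translating the potential by $s_0$ replaces $\varphi_\pm$ by $e^{\mp\mu s_0}\varphi_\pm(\,\cdot-s_0)$, and this leaves the Wronskian unchanged. So the two Dirichlet Green's functions of $\Omega$ agree on $\{s>a\}\times\{s<-a\}$. Taking normal derivatives in both variables shows that the kernels of $\Lambda_{q_1}$ and $\Lambda_{q_2}$ agree on ${\bf F}\times{\bf B}$.
\end{proof}

\end{document}
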